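\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\vac}{\mathbf{1}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\wt}{wt}
\newcommand{\pf}{\noindent\textbf{Proof:}\quad}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\title{Module categories of finite orbifolds\\ of vertex algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

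\begin{document}
\maketitle

\begin{abstract}
Let $V$ be a simple vertex algebra and $G$ a finite automorphism group.
We prove that the category of all weak $V^G$-modules is equivalent to
the category of $G$-equivariant twisted $V$-modules. No rationality,
cofiniteness or grading is assumed, and we determine exactly how far
simplicity can be relaxed. It follows that every irreducible
$V^G$-module occurs in an irreducible twisted $V$-module. For vertex
operator algebras it also follows that $V^G$ is rational if and only if
$V$ is $g$-rational for every $g\in G$.
\end{abstract}

\section{Introduction}

Extending a vertex operator algebra (VOA) by simple currents and passing
to the fixed points of a finite group are opposite constructions, and in
both one wants to describe the modules of one algebra by those of the
other. Let $V^0$ be a simple, rational, $C_2$-cofinite VOA of CFT-type,
and let $V_D=\oplus_{\alpha\in D}V^\alpha$ be a simple current extension
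graded by a finite abelian group $D$. Yamauchi \cite{Y} proved that the
weak $\chi$-twisted $V_D$-modules are completely reducible for every
$\chi\in D^*$, and that each irreducible $V^0$-module lies in an
irreducible $\chi$-twisted $V_D$-module for a unique $\chi$. He related
this to the orbifold conjecture, which goes back to \cite{DVVV}. For a
simple rational VOA $V$ and a finite automorphism group $G$, the
conjecture has two parts:
\begin{itemize}
\item[(O1)] $V^G$ is rational.
\item[(O2)] Every irreducible $V^G$-module occurs in a $g$-twisted
$V$-module for some $g\in G$.
\end{itemize}

Much is now known under finiteness hypotheses. Dong and Han \cite{DH}
showed for solvable $G$ that the rationality of $V^G$ implies the
$g$-rationality of $V$, and they studied the converse for abelian $G$.
Simple $\Z_{\geq0}$-graded extensions of strongly rational VOAs are
strongly rational by \cite{CMSY}. Dong, Ren and Xu \cite{DRX} proved (O2)
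when $V^G$ is regular, under a positivity condition on the weights.
McRae \cite{Mc} identified a category of $V^G$-modules with a category of
$G$-equivariant twisted $V$-modules, assuming that the former is a vertex
tensor category containing $V$. After the solvable case \cite{Mi,CM},
Riesen \cite{R} proved that $V^G$ is $C_2$-cofinite whenever $V$ is
simple, $C_2$-cofinite and of CFT-type. This gives (O1) for strongly
rational $V$, and it makes McRae's theorem applicable to the
grading-restricted modules of any such $V^G$. Sun and Yang \cite{SuY}
deduced that a simple VOA $V$ of CFT-type is regular if and only if $V^G$
is regular. Without finiteness hypotheses, (O2) has been checked in
examples. For weak modules, Tanabe proved it for $V_L^+$ with $L$ a
non-degenerate even lattice \cite{T3}, and for the rank one $M(1)^+$ in
the presence of a Whittaker vector \cite{T2}.

In this paper we show that no finiteness hypothesis is needed. Call the
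action of $G$ on a vertex algebra $V$ \emph{free} if $(1-g)V$ generates
$V$ as an ideal for every $g\neq1$. A faithful action on a simple vertex
algebra is free. Our main result, Theorem \ref{main}, is the following.
\begin{quote}
\emph{Let a finite group $G$ act on a vertex algebra $V$. The functor
$M\mapsto M^G$, from $G$-equivariant twisted weak $V$-modules to weak
$V^G$-modules, is an equivalence if and only if the action is free.}
\end{quote}
For VOAs the equivalence preserves admissible modules and irreducible
ordinary modules. Hence (O2) holds for every simple vertex algebra, every
finite group and every irreducible weak module. Moreover, for a simple
VOA, $V^G$ is rational (regular) if and only if $V$ is $g$-rational
($g$-regular) for all $g\in G$. This contains the two theorems of
\cite{Y} quoted above. It also shows that permutation orbifolds of simple
rational VOAs are rational. We do not prove (O1) in general, but only
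reduce it to groups of prime order. Unlike \cite{Mc}, we do not construct
tensor structures.

Since tensor products of modules are not available, we work directly with
correlation functions. A $V^G$-module $W$ determines the correlation
functions that a twisted module containing $W$ would have, but only as
formal series along the diagonal $z_1=\dots=z_n$. The task is to extend
them away from the diagonal. Here we use a device of Riesen \cite{R}:
one inserts auxiliary fields, so that two averaging identities yield
enough differential equations, and then removes these fields by taking a
vacuum coefficient. Lemmas \ref{average} and \ref{hyper} below are
essentially his. He applies them to translations in a relative
$C_2$-quotient of $V$, and we apply them to dilations on an arbitrary
module. The main new steps are a bound for the pole at the origin
(Proposition \ref{pole}), an identity for the monodromy (Theorem
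\ref{puiseux}), and a criterion which forces truncation in the induced
module (Lemma \ref{detect}). The notion of a free action and the final
splitting into twisted sectors are modelled on the Galois theory of
commutative rings \cite{CHR}.

Section 2 studies the correlation functions of a $V^G$-module. In
Section 3 we construct induced modules from them, prove the main theorem,
and apply it to simple current extensions and permutation orbifolds.

\section{Representation theory of fixed point subalgebras}

From now on $V$ is a vertex algebra over $\C$ with translation operator
$\mathcal D$, and $G$ is a finite group of order $d$ acting on $V$ by
automorphisms. We assume $d\geq2$, since there is nothing to prove for
$d=1$. On any $G$-module we put $\pi=d^{-1}\sum_{g\in G}g$. A module
always means a weak module.

\begin{df}
Let $T$ be a positive integer. A \emph{fractional $V$-module} is a vector
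space $M$ with a linear map $Y_M(\cdot,z):V\to\Hom(M,M((z^{1/T})))$ such
that $Y_M(\vac,z)=\id$ and, for $a,b\in V$ and all large $N$,
\begin{gather}
(z_1-z_2)^N[Y_M(a,z_1),Y_M(b,z_2)]=0,\label{loc}\\
\bigl\{(z_1-z_2)^NY_M(a,z_1)Y_M(b,z_2)\bigr\}\big|_{z_1=z_2+z_0}
=z_0^NY_M(Y(a,z_0)b,z_2).\label{ass}
\end{gather}
Let $\sigma$ be the substitution $z^k\mapsto e^{2\pi\sqrt{-1}k}z^k$. We
call $M$ a \emph{$g$-twisted module} if moreover
$\sigma Y_M(a,z)=Y_M(ga,z)$ for all $a\in V$.
\end{df}

It is well known that this agrees with the definition by the twisted
Jacobi identity, and that on a twisted module one may take any $N\geq0$
such that $a_nb=0$ for $n\geq N$ (cf.\ \cite{Li,Ba}). Modules with
fractional powers and no prescribed monodromy were considered in
\cite{T1}.

Let $E\subset V$ be a finite-dimensional $G$-stable subspace. An
\emph{order} for $E$ is an even integer $N>0$ such that $a_nb=0$ for
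$a,b\in E$ and $n\geq N$. For a finite ordered set $I$ write
$z_I=(z_i)_{i\in I}$ and $\Delta(z_I)=\prod_{i<j}(z_i-z_j)^N$. For
$x=\otimes_{i\in I}a_i\in E^{\otimes I}$ put
\[
Z_x(z_I)=\Delta(z_I)\prod_{i\in I}Y_M(a_i,z_i),\qquad
\Phi_x(y_I)=\Delta(y_I)\prod_{i\in I}Y(a_i,y_i)\vac\in V[[y_I]],
\]
and extend linearly in $x$. By locality, neither expression depends on
the ordering of $I$. On a twisted module, repeated use of \eqref{ass}
gives
\begin{equation}\label{nass}
Z_x(z_I)\big|_{z_i=z+y_i}=Y_M(\Phi_x(y_I),z).
\end{equation}

\begin{df}
An object of the category $\cC(V,G)$ is a direct sum
$M=\oplus_{g\in G}M_g$, where $M_g$ is a $g$-twisted $V$-module, together
with a linear action of $G$ such that $hY_M(a,z)=Y_M(ha,z)h$ and
$hM_g=M_{hgh^{-1}}$. A morphism is a linear map which preserves the
summands and commutes with $G$ and with the vertex operators.
\end{df}

The invariants $M^G$ of an object form a $V^G$-module.

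\begin{df}
Let $I_g$ be the span of the vectors $(a-ga)_nb$ with $a,b\in V$ and
$n\in\Z$. The action of $G$ is \emph{free} if $I_g=V$ for all $g\neq1$.
\end{df}

\begin{lem}\label{free}
The space $I_g$ is the ideal generated by $(1-g)V$. In particular, a
faithful action on a simple vertex algebra is free. If the action is not
free, then $\cC(V,G)$ has a non-zero object $M$ with $M^G=0$.
\end{lem}

\pf
Clearly $I_g$ contains $(1-g)V$, is $\mathcal D$-stable, and lies in every
ideal containing $(1-g)V$. By locality, the coefficients of
$(z_1-z_2)^NY(c,z_1)Y(a-ga,z_2)b$ lie in $I_g$ for large $N$. As
multiplication by $z_1-z_2$ is injective on $(V/I_g)((z_1))((z_2))$, we
see that $I_g$ is an ideal.

Suppose that $g\neq1$ and $L=V/I_g\neq0$. Then $Y_L(ga,z)=Y_L(a,z)$. Let
$\langle g\rangle$ act on $L$ by a non-trivial character, and put
$M=M_1=\C[G]\otimes_{\C[\langle g\rangle]}L$ with
$Y_M(a,z)(h\otimes l)=h\otimes Y_L(h^{-1}a,z)l$. Then
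$M^G\simeq L^{\langle g\rangle}=0$.
\qed

\medskip
In what follows the action is assumed to be free unless otherwise stated.

\begin{lem}\label{separate}
Let $M$ be a fractional module, $m\in M$ and $g\neq h$. If
$Y_M(ga,z)m=Y_M(ha,z)m$ for all $a\in V$, then $m=0$.
\end{lem}

\pf
We have $Y_M(a',z)m=0$ for $a'\in(1-hg^{-1})V$. By \eqref{loc} and
\eqref{ass}, $Y_M(a'_nb,z)m=0$ for all $b$ and $n$. The vectors $a'_nb$
span $V$, so $m=Y_M(\vac,z)m=0$.
\qed

\subsection{Auxiliary tensors}

For $S\subset I$ put
$E_S=(E^{\otimes S})^G\otimes E^{\otimes(I\setminus S)}\subset
E^{\otimes I}$. For a family $(\xi_i)_{i\in I}$ of numbers or operators
put $\xi(S)=\sum_{i\in S}\xi_i$. A \emph{block} is a tensor of the form
$\otimes_{g\neq1}(b_g-gb_g)$. We use the same word for the set $B$ of its
$d-1$ positions, which we identify with $G\setminus\{1\}$.

\begin{lem}\label{average} \textup{(\cite{R})}
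\textup{(i)} If $A\subset I$ has $d$ elements, then
$E^{\otimes I}=\sum_{\emptyset\neq S\subset A}E_S$.

\noindent\textup{(ii)} For a vector $v$ in any $G$-module,
\[
v\otimes\bigotimes_{g\in B}(b_g-gb_g)
=\sum_{S\subset B}(-1)^{|B\setminus S|}
\Bigl(\sum_{h\in G}hv\otimes\bigotimes_{g\in S}hb_g\Bigr)
\otimes\bigotimes_{g\in B\setminus S}gb_g ,
\]
where each factor is kept in its own position.
\end{lem}

\pf
(i) Identify $A$ with $G$. Each summand of
$\sum_h\otimes_{g\in G}(hga_g-a_g)$ has a zero factor. Expand this sum
and collect the terms according to the set $S$ of positions at which
$hga_g$ is chosen. For $S=\emptyset$ we obtain $\pm d\otimes_ga_g$, and
for $S\neq\emptyset$ a tensor invariant in the positions $S$. (This is
Benson's identity from \cite{F}.)

(ii) The right side is $\sum_hhv\otimes\bigotimes_{g\neq1}(hb_g-gb_g)$,
in which only $h=1$ contributes.
\qed

\medskip
Fix an index set $J$ consisting of $2d$ blocks and one further position.

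\begin{lem}\label{vacuum}
There are a finite-dimensional $G$-stable subspace $E_0\subset V$ and
finitely many tensors $x_\alpha\in E_0^{\otimes J}$ with the following
properties. Each $x_\alpha$ is the product of $2d$ blocks, whose vectors
$b_g$ lie in $E_0$, and one vector. For every order $N$ for $E_0$ there
are polynomials $Q_\alpha$ such that
\begin{equation}\label{vac}
\sum_\alpha Q_\alpha(\partial/\partial y_J)\Phi_{x_\alpha}(y_J)
\big|_{y_J=0}=\vac .
\end{equation}
\end{lem}

\pf
Using $V=I_g$ repeatedly, we write $\vac$ as a finite sum of coefficients
of series $\prod_{j\in J}Y(a_j,y_j)\vac$ in which $x=\otimes_ja_j$ has the
required shape. Such a series is the product of $\Phi_x$ and an expansion
of the homogeneous function $\Delta^{-1}$. So each of its coefficients is
a finite linear combination of coefficients of $\Phi_x$.
\qed

\medskip
We fix $E_0$ and the $x_\alpha$, and we always take $E\supset E_0$. Let
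$I$ be disjoint from $J$. A \emph{test family} is a family $\cS$ of
subsets of $I\sqcup J$ of one of the following two types:
\begin{itemize}
\item[(a)] all non-empty subsets of a set of $d$ positions;
\item[(b)] all sets $\{i\}\cup S$ with $S\subset B$, for a fixed block
$B\subset J$ and a fixed $i\notin B$.
\end{itemize}
By Lemma \ref{average}, for every test family $\cS$ and every
$x\in E^{\otimes I}$,
\begin{equation}\label{test}
x\otimes x_\alpha\in\sum_{S\in\cS}E_S .
\end{equation}

\begin{lem}\label{hyper} \textup{(cf.\ \cite{R})}
The polynomials $p_\cS(\xi)=\prod_{S\in\cS}\xi(S)$, where $\cS$ runs
through the test families, have no common zero in $\C^{I\sqcup J}$ other
than $0$.
\end{lem}

\pf
The real and imaginary parts of a common zero are common zeros, so let
$\xi$ be a real one. By type (a), fewer than $d$ coordinates of $\xi$ are
positive and fewer than $d$ are negative. Hence $\xi$ vanishes on some
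block $B$. By type (b), it vanishes outside $B$ as well.
\qed

\subsection{Correlation functions}

Let $W$ be a $V^G$-module. Put $z_i=ze^{t_i}$ and
$\theta_i=\partial/\partial t_i$. Motivated by \eqref{nass}, for
$x\in E^{\otimes I}$ we define
\[
\Psi_x(z;t_I)=Y_W\bigl(\pi\Phi_x(y_I),z\bigr)\big|_{y_i=z(e^{t_i}-1)}
=\sum_{n\in\Z}\Psi_{x,n}(t_I)z^n .
\]
Then $\Psi_xw\in W((z))[[t_I]]$ for $w\in W$, and $\Psi_{gx}=\Psi_x$ for
$g\in G$. From $\sum_i\partial\Phi_x/\partial y_i=\mathcal D\Phi_x$ we
obtain
\begin{equation}\label{euler}
\theta(I)\Psi_{x,n}=n\Psi_{x,n}.
\end{equation}
The fraction $F_x=\Delta(z_I)^{-1}\Psi_x$ does not depend on $E$ or $N$.

For $f\in W[[t_I]]$ let $\ord f$ be the least total degree of a non-zero
term, with $\ord0=\infty$. Fix $w\in W$. For an integer $\mu\geq0$, let
$\rho_x(\mu)$ be the least integer $\rho\geq0$ such that
$\ord\Psi_{x,n}w>\mu$ for all $n<-\rho$. Thus $\rho_x(\mu)$ is the order
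of the pole in $z$ among the terms of $\Psi_xw$ of degree at most $\mu$.
It is finite and non-decreasing in $\mu$.

\begin{lem}\label{factor}
Let $I=S\sqcup S'$, $x\in E^{\otimes S}$ and $x'\in E^{\otimes S'}$, and
suppose that $x$ or $x'$ is $G$-invariant. Define
$\Theta_{k,l}\in W[[t_I]]$ by
\[
\sum_{k,l\in\Z}\Theta_{k,l}\,\zeta^k\eta^l=
\prod_{i\in S,\,j\in S'}(\zeta e^{t_i}-\eta e^{t_j})^N\;
\Psi_x(\zeta;t_S)\Psi_{x'}(\eta;t_{S'})w .
\]
\textup{(i)} The terms of $\Theta_{k,l}$ of degree $\mu_1$ in $t_S$ and
degree $\mu_2$ in $t_{S'}$ vanish unless $k\geq-\rho_x(\mu_1)$ and
$l\geq-\rho_{x'}(\mu_2)$.

\noindent\textup{(ii)} $\Psi_{x\otimes x',n}w=\sum_{k+l=n}\Theta_{k,l}$
and $\theta(S)\Theta_{k,l}=k\Theta_{k,l}$.
\end{lem}

\pf
One of $\Phi_x$ and $\Phi_{x'}$ has coefficients in $V^G$. Hence
\eqref{nass} for $M=V$ gives
\[
\prod_{i\in S,\,j\in S'}(\xi+y_i-y_j)^N\;
Y(\pi\Phi_x(y_S),\xi)\,\pi\Phi_{x'}(y_{S'})
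=\pi\Phi_{x\otimes x'}(\xi+y_S,y_{S'}).
\]
The coefficient of a monomial in $y_I$ is therefore a finite sum
$R(\xi)=\sum_\beta f_\beta(\xi)Y(u_\beta,\xi)u'_\beta$, with polynomials
$f_\beta$ and $u_\beta,u'_\beta\in V^G$, which has no negative powers of
$\xi$. By the Jacobi identity on $W$, the series
$\sum_\beta f_\beta(\zeta-\eta)Y_W(u_\beta,\zeta)Y_W(u'_\beta,\eta)w$ is
unchanged when the two operators are interchanged, and its value at
$\zeta=\eta$ is $Y_W(R(0),\eta)w$.

Now substitute $y_i=\zeta(e^{t_i}-1)$ for $i\in S$ and
$y_j=\eta(e^{t_j}-1)$ for $j\in S'$. We find that $\Psi_x$ and $\Psi_{x'}$
may be interchanged in the definition of $\Theta_{k,l}$. The two orders
give the two bounds in (i). Putting $\zeta=\eta=z$ gives the first formula
in (ii), and the second follows from \eqref{euler}.
\qed

\medskip
By linearity, the series $\Theta_{k,l}$ are defined for every tensor in
$E_S$. The next lemma describes the collision of fields. Its second part
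lets us remove the auxiliary tensors.

\begin{lem}\label{collide}
\textup{(i)} Let $x\in E^{\otimes I}$ and $x'\in E^{\otimes S}$ with $S$
disjoint from $I$. Let $Q$ be a polynomial and
$v=Q(\partial/\partial y_S)\Phi_{x'}|_{y_S=0}$. Then
$F_{x\otimes\vac}=F_x$ and
\begin{equation}\label{cluster}
F_{x\otimes v}(z_I,z')=Q(\partial/\partial z_S)
\bigl\{\Delta(z_S)F_{x\otimes x'}(z_I,z_S)\bigr\}
\big|_{z_j=z'\ (j\in S)} .
\end{equation}
\textup{(ii)} There are an integer $N'$ and operators
$\mathcal L_\alpha\in
\C[z^{\pm1},e^{t_i}\ (i\in I),\theta_j\ (j\in J)]$
such that, for all $x\in E^{\otimes I}$,
\begin{equation}\label{remove}
\prod_{i\in I}(e^{t_i}-1)^{N'}\,\Psi_x
=\sum_\alpha\mathcal L_\alpha\Psi_{x\otimes x_\alpha}\big|_{t_J=0}.
\end{equation}
In particular, there is an integer $C_1\geq0$ such that
$\rho_x(\mu)\leq\max_\alpha\rho_{x\otimes x_\alpha}(\mu+C_1)+C_1$ for all
such $x$ and all $\mu$.
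\end{lem}

\pf
(i) The first formula is clear. For the second, note that
$Q(\partial/\partial y_S)\Phi_{x'}|_{y_j=y'}=e^{y'\mathcal D}v
=Y(v,y')\vac$. Apply $\prod_{i\in I}Y(a_i,y_i)$ to this identity, clear
the denominators, and apply $Y_W(\pi\,\cdot\,,z)$ with $y_i=z_i-z$.

(ii) Combine (i) with \eqref{vac}, and put $z'=z$. After multiplication
by $\Delta(z_I)$ this expresses $\Psi_x$ through derivatives in $z_J$ of
$\Psi_{x\otimes x_\alpha}\prod_{i\in I,j\in J}(z_i-z_j)^{-N}$ at
$z_j=z$. The only denominators are powers of $z$ and of
$z_i-z=z(e^{t_i}-1)$, which proves \eqref{remove}. For the last assertion,
take $C_1$ at least as large as $N'|I|$ plus the orders of the
$\mathcal L_\alpha$, and at least as large as their pole orders in $z$.
\qed

\subsection{The pole at the origin}

We now show that $\rho_x$ is bounded. This is automatic when $W$ has a
compatible grading which is bounded below, but for a weak module there is
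no a priori control on the growth of $\rho_x$.

\begin{lem}\label{zero}
For each $I$ there is an integer $\ell\geq2$ with the following property.
Let $x\in E^{\otimes I}$, and suppose that
$f=\Psi_{x\otimes x_\alpha,n}w$ has finite order $\mu$. Let $P$ be a monic
polynomial of degree $m\geq1$ such that
\[
\ord P(\theta(S))\Psi_{v,n}w>\mu-m
\]
for all $S\subset I\sqcup J$ and all $v\in E_S$. Then $\mu<\ell m$.
\end{lem}

\pf
Let $\psi\neq0$ be the homogeneous part of $f$ of degree $\mu$, and let
$\cS$ be a test family. By \eqref{test}, the series
$\prod_{S\in\cS}P(\theta(S))f$ has order greater than $\mu-m|\cS|$. Its
part of degree $\mu-m|\cS|$ is $p_\cS(\theta)^m\psi$, so
$p_\cS(\theta)^m\psi=0$.

By Lemma \ref{hyper} and the Nullstellensatz, the ideal generated by the
$p_\cS$ contains all monomials of some degree $\ell_0\geq1$. Let $\ell$ be
$\ell_0$ times the number of test families. Then the ideal generated by
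the $p_\cS^m$ contains all monomials of degree at least $\ell m$. Some
monomial of degree $\mu$ in the $\theta_i$ does not annihilate $\psi$, so
$\mu<\ell m$.
\qed

\begin{prop}\label{pole}
For all $x\in E^{\otimes I}$ and $w\in W$, we have $\Psi_{x,n}w=0$ for
$n\ll0$.
\end{prop}

\pf
Fix $w$, and let $\rho(\mu)$ be the maximum of $\rho_x(\mu)$ over
$x\in E^{\otimes j}$ with $j\leq d$. It is finite because $\dim E<\infty$.
Choose $\ell$ and $C_1$ in Lemmas \ref{zero} and \ref{collide} so that
they serve for all $|I|\leq d$. Put $q=1-1/\ell$ and $r=d+|J|$.

\emph{Step 1: longer tensors.} Suppose that $s,C\geq0$ and
$\mu^*\leq\infty$ satisfy
\begin{equation}\label{hyp}
\rho(\mu)\leq s\mu+C\qquad\text{for all integers }0\leq\mu\leq\mu^*.
\end{equation}
Then $\rho_x(\mu)\leq s\mu+|I|C$ for all $I$, all $x\in E^{\otimes I}$ and
all $\mu\leq\mu^*$. This is clear for $|I|\leq d$. For $|I|>d$ it follows
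by induction from Lemma \ref{average}(i) and Lemma \ref{factor}.

Now let $|I|\leq d$, let $v\in E_S\subset E^{\otimes(I\sqcup J)}$, and
let $\mu\leq\mu^*$. By Lemma \ref{factor}(i), the series $\Theta_{k,l}$
attached to $v$ satisfy
\begin{equation}\label{small}
\ord\Theta_{k,l}>\mu\qquad\text{if}\quad
\min(k,\,l,\,k+l)<-(s\mu+rC).
\end{equation}

\emph{Step 2: lowering the slope.} Assume \eqref{hyp}. Let
$0\leq\nu\leq\mu^*$ be an integer and let $n<-(s\nu+rC)$. By
\eqref{small}, the series
\[
\theta(S)^m\Psi_{v,n}w=\sum_kk^m\Theta_{k,n-k}
\]
has order greater than $\nu$, for every $m\geq0$ and every $v\in E_S$.
Let $x\in E^{\otimes I}$ with $|I|\leq d$, and suppose that
$\Psi_{x\otimes x_\alpha,n}w$ has finite order $\mu$. By \eqref{test} we
have $\mu>\nu$. Lemma \ref{zero}, applied to $P(\xi)=\xi^{\mu-\nu}$, gives
$\mu<\ell(\mu-\nu)$, that is, $\mu>\nu/q$. Hence
$\rho_{x\otimes x_\alpha}(\mu')\leq s\lceil q\mu'\rceil+rC$ whenever
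$\lceil q\mu'\rceil\leq\mu^*$. By Lemma \ref{collide}(ii),
\begin{equation}\label{improve}
\rho(\mu)\leq s\lceil q(\mu+C_1)\rceil+rC+C_1
\qquad\text{if}\quad\lceil q(\mu+C_1)\rceil\leq\mu^*.
\end{equation}

Choose an integer $\mu_0\geq0$ such that
$\lceil q(\mu+C_1)\rceil\leq\mu-1$ for $\mu>\mu_0$. Put $C=\rho(0)$ and
$s=\max(\rho(\mu_0),rC+C_1)$. Then \eqref{hyp} holds with $\mu^*=\mu_0$.
If $\mu>\mu_0$ and it holds with $\mu^*=\mu-1$, then \eqref{improve} gives
$\rho(\mu)\leq s(\mu-1)+rC+C_1\leq s\mu$. So \eqref{hyp} holds with
$\mu^*=\infty$. Now \eqref{improve} allows us to replace $s$ by $qs$, at
the cost of enlarging $C$. After finitely many such replacements we have
\eqref{hyp} with $\mu^*=\infty$ and $s\leq1/(4\ell)$.

\emph{Step 3: vanishing.} Let $n\leq0$ and $|I|\leq d$, and suppose that
$\Psi_{x\otimes x_\alpha,n}w$ has finite order $\mu$. Put
$R=\lfloor s\mu+rC\rfloor$ and $P(\xi)=\prod_{|k|\leq R}(\xi-k)$. If
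$|k|>R$, then $k<-R$ or $n-k<-R$. By \eqref{small},
\[
P(\theta(S))\Psi_{v,n}w=\sum_{|k|>R}P(k)\Theta_{k,n-k}
\]
has order greater than $\mu$ for every $v\in E_S$. Lemma \ref{zero} gives
\[
\mu<\ell(2R+1)\leq\mu/2+\ell(2rC+1),
\]
so $\mu<2\ell(2rC+1)$. On the other hand,
$\ord\Psi_{x\otimes x_\alpha,n}w\to\infty$ as $n\to-\infty$. Therefore
$\Psi_{x\otimes x_\alpha,n}w=0$ for $n\ll0$. By Lemma \ref{collide}(ii),
$\rho$ is bounded. Step 1 with $s=0$ completes the proof.
\qed

\subsection{Monodromy}

Let $T$ be a positive common multiple of $d$ and of all non-zero
determinants of matrices of size at most $|J|+1$ with entries $0$ and $1$.
It depends only on $d$. Put $\mathcal E_I=\C[t_i,e^{\pm t_i/T}\ (i\in I)]$.

\begin{lem}\label{exp}
For $x\in E^{\otimes I}$, $w\in W$ and $n\in\Z$, we have
$\Psi_{x,n}w\in W\otimes\mathcal E_I$. If $x\in E_S$, then $\Psi_{x,n}w$
is a finite sum of eigenvectors of $\theta(S)$ with integral eigenvalues.
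\end{lem}

\pf
By Proposition \ref{pole} and Lemma \ref{factor}(i), the series
$\Theta_{k,l}$ vanish unless $k$ and $l$ exceed a fixed bound. The second
assertion follows from Lemma \ref{factor}(ii).

So there is a monic non-constant polynomial $P$ with integral roots such
that $P(\theta(S))\Psi_{v,n}w=0$ for all $S\subset I\sqcup J$ and
$v\in E_S$. By \eqref{test}, $f=\Psi_{x\otimes x_\alpha,n}w$ is
annihilated by $\prod_{S\in\cS}P(\theta(S))$ for each test family $\cS$.
By Lemma \ref{hyper}, the top degree parts of these polynomials have no
common zero except $0$, so the polynomials generate an ideal of finite
codimension. Hence $f$ is a finite sum of terms
$w't^\beta e^{\sum k_it_i}$, where $w'\in W$ and $k$ is a zero of this
ideal.

Fix such a $k$ and a position $i$. Every test family in $\{i\}\cup J$
contains a set $S$ with $k(S)\in\Z$. By Lemma \ref{hyper} for
$\{i\}\cup J$, the corresponding forms $\xi(S)$ span all linear forms on
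$\C^{\{i\}\cup J}$. Cramer's rule gives $k_i\in\frac1T\Z$. Thus
$f\in W\otimes\mathcal E_{I\sqcup J}$.

This holds for every $n$. So by \eqref{remove},
$\prod_i(e^{t_i}-1)^{N'}\Psi_{x,n}w$ lies in $W\otimes\mathcal E_I$. By
\eqref{euler} this product is a finite sum of eigenvectors of $\theta(I)$,
and its component of eigenvalue $n$ is $\pm\Psi_{x,n}w$. As
$W\otimes\mathcal E_I$ is stable under $\theta(I)$, the lemma follows.
\qed

\medskip
Suppose that $I$ contains a copy of $G$, and let
$x=(\otimes_{g\in G}a_g)\otimes x'$. For $A\subset G$, let $x^A$ be the
tensor obtained from $x$ by replacing $a_g$ with $ga_g$ for every
$g\in G\setminus A$. Write $\sigma_i$ for the substitution $\sigma$ in the
variable $z_i$, and $\sigma_A=\prod_{i\in A}\sigma_i$.

\begin{thm}\label{puiseux}
\textup{(i)} For every $x\in E^{\otimes I}$ and $w\in W$, the series
$z^n\Psi_{x,n}w$ is a homogeneous element of degree $n$ of
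$W[z_i^{\pm1/T}\ (i\in I)]$, and it is zero for $n\ll0$.

\noindent\textup{(ii)} For $x=(\otimes_{g\in G}a_g)\otimes x'$, we have
$\sum_{A\subset G}(-1)^{|G\setminus A|}\sigma_A\Psi_{x^A}=0$.
\end{thm}

\pf
Fix $\gamma\in\C$ and $\epsilon\in\{0,1\}$. Let $\tau_i$ be the
automorphism of $\mathcal E_I$ which fixes the other variables and sends
$t_i^je^{kt_i}$ to
$e^{2\pi\sqrt{-1}\epsilon k}(t_i+\gamma)^je^{kt_i}$. Put
$\tau_S=\prod_{i\in S}\tau_i$. An eigenvector of $\theta(S)$ with integral
eigenvalue is a sum of terms $p(t)e^{\sum k_it_i}$ with $k(S)\in\Z$ and
$\theta(S)p=0$. So Lemma \ref{exp} gives
\begin{equation}\label{fix}
\tau_S\Psi_v=\Psi_v\qquad\text{for }v\in E_S .
\end{equation}
We claim that
\begin{equation}\label{tau}
\sum_{A\subset G}(-1)^{|G\setminus A|}\tau_A\Psi_{x^A}=0 .
\end{equation}
For $i\in I$, the map $\tau_i$ commutes with all the operations in
\eqref{remove}. We may therefore replace $x$ by $x\otimes x_\alpha$, and
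so assume that $x'$ contains a block $\otimes_{g\in B}(b_g-gb_g)$. Apply
Lemma \ref{average}(ii) to $v=\otimes_{g\in A}a_g$, and use \eqref{fix}
for the set $A\cup S$. We obtain
\[
\tau_B\tau_A\Psi_{x^A}=\sum_{S\subset B}(-1)^{|B\setminus S|}
\tau_{B\setminus S}\sum_{h\in G}\Psi_{x(A,S,h)} .
\]
Here $x(A,S,h)$ has the entries $ha_g$ on $A$, $ga_g$ on $G\setminus A$,
$hb_g$ on $S$ and $gb_g$ on $B\setminus S$, and it agrees with $x$
elsewhere. For fixed $S$ and $h$, the sum
$\sum_A(-1)^{|G\setminus A|}x(A,S,h)$ contains the factor
$\otimes_{g\in G}(ha_g-ga_g)=0$. As $\tau_B$ is invertible, \eqref{tau}
follows.

Take $\epsilon=0$, and let $\nu_i$ be the derivative of $\tau_i$ with
respect to $\gamma$ at $\gamma=0$. Differentiating \eqref{tau} gives a sum
over $g_0\in G$ of terms $\nu_{g_0}\Psi_v$, where
$v=a_{g_0}\otimes\bigotimes_{g\neq g_0}(a_g-ga_g)\otimes x'$. This tensor
is zero unless $g_0=1$. It follows that $\nu_i\Psi_v=0$ whenever $v$
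contains a block not involving the position $i$. By \eqref{remove},
$\nu_i\Psi_x=0$ for all $x$ and $i$. So only exponentials occur in
$\Psi_{x,n}w$. Now (i) follows from \eqref{euler} and Proposition
\ref{pole}, and (ii) is \eqref{tau} with $\epsilon=1$ and $\gamma=0$.
\qed

\section{Module categories of fixed point subalgebras}

By Theorem \ref{puiseux} we may regard $\Psi_x$ as a series in the
variables $z_i^{\pm1/T}$. We now build a twisted module which has the
$F_x$ as its correlation functions.

\subsection{Induced modules}

Let $\A$ be the free associative algebra on symbols $a_k$, where $a\in V$
and $k\in\frac1T\Z$, subject only to linearity in $a$. The group $G$ acts
on $\A$. Write $Y(a,z)=\sum_ka_kz^{-k-1}$. For a $V^G$-module $W$, define
a linear map $\varepsilon:\A\to\End W$ by $\varepsilon(1)=\id$ and
\[
\varepsilon\bigl(Y(a^1,z_1)\cdots Y(a^n,z_n)\bigr)
=F_{a^1\otimes\dots\otimes a^n},
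\]
where $\Delta^{-1}$ is expanded in the domain $|z_1|>\dots>|z_n|$. The
product with this expansion is defined, because each homogeneous component
of $\Psi_xw$ is a finite sum.

We have $\varepsilon(gX)=\varepsilon(X)$ for $g\in G$ and $X\in\A$, and
$\varepsilon(Y(u,z))=Y_W(u,z)$ for $u\in V^G$. If $x'$ is invariant, then
Lemma \ref{factor} says that
$\Psi_{x\otimes x'}=\prod_{i\in S,j\in S'}(z_i-z_j)^N\Psi_x\Psi_{x'}$.
Dividing by $\Delta$, we obtain
\begin{equation}\label{mult}
\varepsilon(XX')=\varepsilon(X)\varepsilon(X')
\qquad\text{for }X\in\A,\ X'\in\A^G .
\end{equation}

\begin{df}
Let $\mathcal R$ be the space of all $\sum_iX_i\otimes w_i\in\A\otimes W$
such that $\sum_i\varepsilon(XX_i)w_i=0$ for every $X\in\A$. The
\emph{induced module} is $\Ind W=(\A\otimes W)/\mathcal R$.
\end{df}

The space $\mathcal R$ is stable under $\A$ and $G$, so both act on
$\Ind W$. A homomorphism of $V^G$-modules commutes with $\varepsilon$, so
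$\Ind W$ is functorial in $W$.

\begin{lem}\label{basic}
Let $M=\Ind W$.

\noindent\textup{(i)} The map $w\mapsto1\otimes w$ identifies $W$ with
$M^G$, compatibly with the action of $V^G$, and
$\pi(Xw)=\varepsilon(X)w$. If $m\in M$ and $\pi(\A m)=0$, then $m=0$.

\noindent\textup{(ii)} On $M$ we have $Y(\vac,z)=\id$, and \eqref{loc}
holds whenever $a,b\in E$ and $N$ is an order for $E$.

\noindent\textup{(iii)} For $X\in\A$, $m\in M$ and $x'\in E^{\otimes S}$,
the series $\pi XZ_{x'}(z_S)m$ has finitely many terms of each total
degree. If $v=Q(\partial/\partial y_S)\Phi_{x'}|_{y_S=0}$, then
\begin{equation}\label{weak}
\pi XY(v,z)m=Q(\partial/\partial z_S)\,\pi XZ_{x'}(z_S)m
\big|_{z_j=z\ (j\in S)} .
\end{equation}
\end{lem}

\pf
(i) If $1\otimes w\in\mathcal R$, then $w=0$. By \eqref{mult},
$X'\otimes w-1\otimes\varepsilon(X')w\in\mathcal R$ for $X'\in\A^G$. These
two facts give the first sentence. The second restates the definition of
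$\mathcal R$.

(ii) By (i) it suffices to check both identities inside $\varepsilon$,
with arbitrary factors on both sides. The first is then
$F_{x\otimes\vac}=F_x$. The second holds because $\Psi_x$ is symmetric and
$(z_i-z_{i+1})^N\Delta^{-1}$ has the same expansion for both orders of the
adjacent variables $z_i$ and $z_{i+1}$.

(iii) We may take $X$ to be a word and $m$ to be a word applied to
$w\in W$. Then $\pi XZ_{x'}(z_S)m$ is the coefficient of a fixed monomial
in $z_I$ in the expansion of $\Delta(z_S)F_{x\otimes x'}w$, for some
$x\in V^{\otimes I}$. The positions in $S$ are consecutive, and only
factors $(z_i-z_j)^{-N}$ with an index in $I$ are expanded. A fixed total
degree involves one homogeneous component of $\Psi_{x\otimes x'}w$, which
is a finite sum. Only finitely many terms of the expansion then give the
prescribed exponents of $z_I$. So \eqref{cluster} can be expanded term by
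term, which gives \eqref{weak}.
\qed

\medskip
We do not yet know that $Y(a,z)m$ is truncated from below. The next lemma
will show this. Fix an order for $E_0$ and polynomials $Q_\alpha$ as in
\eqref{vac}, and let $K\geq0$ bound their degrees. For
$v\in E_0^{\otimes S}$ write $Z_v(z_S)=\sum_\lambda Z_{v,\lambda}z^\lambda$,
where $\lambda\in(\frac1T\Z)^S$. For $S=\emptyset$ this means $Z_v=\id$.

\begin{lem}\label{detect}
Let $M$ be an object of $\cC(V,G)$ or a module $\Ind W$, and let $m\in M$.
Suppose that $\pi Z_{v,\lambda}m=0$ whenever $S\subset J$,
$v\in E_0^{\otimes S}$ and $\lambda(S)\leq K$. Then $m=0$.
\end{lem}

\pf
It suffices to prove that $Z_{x_\alpha,\kappa}m=0$ whenever
$\kappa(J)\leq K$. Indeed, insert \eqref{vac} into \eqref{nass} or
\eqref{weak}, and take the coefficient of $z^0$. Only such $\kappa$
contribute. We obtain $m=0$ in the first case, and $\pi(\A m)=0$, hence
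$m=0$, in the second.

Fix $\kappa$ with $\kappa(J)\leq K$. Let $\kappa^+$ be the sum of its
positive entries and $-\kappa^-$ the sum of its negative entries. There
are at least two blocks, so some block $B$ satisfies
$\sum_{j\in B}|\kappa_j|\leq\frac12(\kappa^++\kappa^-)$. Put
$A=\{j\in J\setminus B\mid\kappa_j<0\}$. For every $S\subset B$,
\begin{equation}\label{half}
\kappa(A\cup S)\leq-\kappa^-+\sum_{j\in B}|\kappa_j|
\leq\tfrac12(\kappa^+-\kappa^-)\leq K .
\end{equation}
Apply Lemma \ref{average}(ii) to the block $B$ and to the tensor product
of $m$ with the factors of $x_\alpha$ in the positions $A$. In the term
indexed by $S$, use locality to move the fields in the positions $A\cup S$
to the right. This writes $Z_{x_\alpha}(z_J)m$ as a sum of series
\[
p(z_J)\,Z_{v'}(z_{J\setminus(A\cup S)})\;\pi Z_v(z_{A\cup S})m,
\]
where $p$ is a polynomial and $v\in E_0^{\otimes(A\cup S)}$. The
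coefficient of $z^\kappa$ in such a series involves only vectors
$\pi Z_{v,\lambda}m$ with $\lambda(A\cup S)\leq\kappa(A\cup S)$. These
vanish by \eqref{half}.
\qed

\begin{prop}\label{induced}
For every $V^G$-module $W$, the module $M=\Ind W$ is an object of
$\cC(V,G)$.
\end{prop}

\pf
\emph{Truncation and associativity.} Let $a\in V$ and $m=Xw$, where $X$ is
a word. The vector $\pi Z_{v,\lambda}a_km$ is a linear combination of
coefficients of $F_{v\otimes a\otimes x}w$, where $x$ is determined by
$X$. If $\lambda(S)\leq K$, these coefficients have total degree at most
$-k+C$, with $C$ independent of $k$, $v$ and $\lambda$. By Theorem
\ref{puiseux}(i) they vanish for $k\gg0$, uniformly in $v$ since
$\dim E_0<\infty$. So $a_km=0$ for $k\gg0$ by Lemma \ref{detect}.

Together with locality, this shows that $Z_{a\otimes b}(z_1,z_2)m$ is
truncated from below in both variables. Apply \eqref{weak} to
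$x'=a\otimes b$ and $Q=(\partial/\partial y_1)^j/j!$, for which
$v=a_{N-1-j}b$. By Lemma \ref{basic}(i) we obtain \eqref{ass}. Hence $M$
is a fractional module.

\emph{Twisted sectors.} Put $R_g(a,z)=\sigma Y(a,z)-Y(ga,z)$ and
\[
M_g=\{m\in M\mid R_g(a,z)m=0\text{ for all }a\in V\}.
\]
For an $\A$-submodule $L\subset M$, let $R_gL$ be the span of the
coefficients of all $R_g(a,z)m$ with $m\in L$. The fields $R_g(a,z)$ are
local with all $Y(b,z)$. Cancelling powers of $z_1-z_2$ as in Lemma
\ref{free}, we see that $M_g$ and $R_gL$ are $\A$-submodules. Thus $M_g$
is a $g$-twisted module, and clearly $hM_g=M_{hgh^{-1}}$. By Lemma
\ref{separate}, applied to the quotient $L/(R_gL+R_hL)$,
\begin{equation}\label{comax}
L=R_gL+R_hL\qquad\text{for }g\neq h .
\end{equation}
By Theorem \ref{puiseux}(ii) and Lemma \ref{basic}(i), the product of the
fields $R_g(a_g,z_g)$ over all $g\in G$ vanishes on $M$, in any order.

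We claim that if $\emptyset\neq\Gamma\subset G$ and the product of the
$R_g$ with $g\in\Gamma$ annihilates $L$ in every order, then
$L\subset\sum_{g\in\Gamma}M_g$. This is clear for $|\Gamma|=1$. Otherwise
choose $g\neq h$ in $\Gamma$. By induction the claim applies to $R_gL$
with $\Gamma\setminus\{g\}$ and to $R_hL$ with $\Gamma\setminus\{h\}$, and
then \eqref{comax} proves it for $L$. Hence $M=\sum_gM_g$.

Suppose that the sum is not direct. Take a shortest non-trivial relation
$\sum_gm_g=0$ with $m_g\in M_g$, and choose $g\neq h$ with
$m_g,m_h\neq0$. Each coefficient of $R_h(a,z)$ turns it into a shorter
relation, so $R_h(a,z)m_g=0$ for all $a$. Then $m_g=0$ by Lemma
\ref{separate}, a contradiction.
\qed

\begin{thm}\label{main}
Let $V$ be a vertex algebra and $G$ a finite group acting on $V$ by
automorphisms. The functor $M\mapsto M^G$, from $\cC(V,G)$ to the category
of all weak $V^G$-modules, is an equivalence if and only if the action is
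free. In that case $\Ind$ is a quasi-inverse. This applies in particular
when $V$ is simple and $G\subset\mathrm{Aut}(V)$.
\end{thm}

\pf
By Lemma \ref{free} it remains to treat a free action. We have
$(\Ind W)^G=W$ by Lemma \ref{basic}(i).

Conversely, let $M\in\cC(V,G)$ and $W=M^G$. By \eqref{nass} we have
$\pi Z_x(z_I)w=\Psi_xw$ for $w\in W$. Hence $\pi(Xw)=\varepsilon(X)w$ for
$X\in\A$. By Lemma \ref{detect}, $\pi(\A m)=0$ only for $m=0$. So the
natural map $\A\otimes W\to M$ has kernel exactly $\mathcal R$, and it
induces an embedding $\Ind W\to M$. This embedding preserves the twisted
sectors, because by Lemma \ref{separate} the summand $M_g$ is the common
kernel of the $R_g(a,z)$. Its cokernel is an object without non-zero
invariants, so it vanishes by Lemma \ref{detect}. Thus $\Ind(M^G)\simeq M$
naturally in $M$.
\qed

\subsection{Irreducible modules and complete reducibility}

For a $g$-twisted module $L$, put $\tilde L=\C[G]\otimes L$ with
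$Y(a,z)(h\otimes l)=h\otimes Y_L(h^{-1}a,z)l$. The summand $h\otimes L$ is
an $hgh^{-1}$-twisted module, which we call a \emph{conjugate} of $L$.
Thus $\tilde L\in\cC(V,G)$, and $\tilde L^G\simeq L$ as $V^G$-modules. A
morphism into $\tilde L$ is determined by its component in $1\otimes L$.
Theorem \ref{main} therefore gives the reciprocity law
\begin{equation}\label{frob}
\Hom_{V^G}(W,L)\simeq\Hom_V((\Ind W)_g,L).
\end{equation}

When $V$ is a VOA, we assume that $G$ fixes the Virasoro vector. We call
a twisted module \emph{admissible} if it has a grading
$M=\oplus_{n\in\frac1T\Z}M(n)$ which is bounded below and satisfies
$a_kM(n)\subset M(n+\wt a-k-1)$. Up to shifts and finite direct sums, this
is the notion of \cite{DLM}, to which we also refer for ordinary modules.
An object of $\cC(V,G)$ is admissible if its summands have such gradings
and $G$ preserves degrees. Recall that $V$ is \emph{$g$-rational} if every
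admissible $g$-twisted module is completely reducible. It is
\emph{$g$-regular} if every $g$-twisted module is a direct sum of
irreducible ordinary ones.

\begin{prop}\label{graded}
Let $V$ be a VOA and $W$ an admissible $V^G$-module. The grading of $W$
extends uniquely to an admissible grading of $M=\Ind W$. If all $W(n)$ are
finite-dimensional, then so are all $M(n)$. If there is $c\in\C$ such that
$L(0)$ acts on each $W(n)$ as $n+c$, then the same holds on $M(n)$.
\end{prop}

\pf
Give $a_k$ the degree $\wt a-k-1$. For homogeneous $x$, the operator
$\Psi_{x,n}$ has degree $n+\wt x-\deg\Delta$, so $\varepsilon$ preserves
degrees. Hence $\mathcal R$, $M$ and the $M_g$ are graded. The uniqueness
of the grading and the assertion on $L(0)$ follow from $M=\A W$.

We may take $E_0$ to be graded. The operators $Z_{v,\lambda}$ of Lemma
\ref{detect} raise degrees by at most a constant, and $\pi$ maps into $W$.
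So that lemma gives $M(n)=0$ for $n\ll0$. By this bound and locality,
$Z_{v,\lambda}$ vanishes on a given $M(n)$ unless every entry of $\lambda$
exceeds a bound depending on $n$. Only finitely many such $\lambda$ have
$\lambda(S)\leq K$. Lemma \ref{detect} thus embeds $M(n)$ in a finite
direct sum of homogeneous subspaces of $W$.
\qed

\medskip
In particular, under Theorem \ref{main} the graded submodules of $W$
correspond to the graded subobjects of $\Ind W$.

\begin{lem}\label{clifford}
A simple object of $\cC(V,G)$ is a finite direct sum of mutually conjugate
irreducible twisted modules. An object $M$ is semisimple if and only if
every $M_g$ is completely reducible. The same statements hold for
admissible objects and graded submodules.
\end{lem}

\pf
This is the usual argument of Clifford and Maschke. A simple object $M$ is
generated over $\A$ by the $G$-orbit of one vector in some $M_g$. So it
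has a maximal proper submodule of the form $M'=\oplus_gM'_g$. The
intersection of the $hM'$ is a proper subobject, hence zero. Thus $M$
embeds in $\oplus_hM/hM'$, which proves the first assertion and one
implication of the second. Conversely, suppose that all $M_g$ are
completely reducible. Then every subobject is the image of a $V$-linear
projection preserving the summands, and we may average this projection
over $G$. In the graded case we use homogeneous vectors and maps.
\qed

\begin{thm}\label{irreducible}
Let $G$ act freely on a vertex algebra $V$.

\noindent\textup{(i)} Every irreducible $V^G$-module $W$ is contained in
an irreducible $g$-twisted $V$-module $L$ for some $g\in G$. The pair
$(g,L)$ is unique up to isomorphism and conjugation. If $V$ is a VOA and
$W$ is admissible or ordinary, then so is $L$.

\noindent\textup{(ii)} Suppose that $V$ has countable dimension. Let $L$
be an irreducible $g$-twisted module, and let $H$ be the group of all $h$
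in the centralizer of $g$ such that $h\otimes L\simeq L$. Then $L$ is a
completely reducible $V^G$-module of finite length, and $\End_{V^G}(L)$ is
a twisted group algebra of $H$. Hence the irreducible $V^G$-modules are
parametrized by the conjugacy classes of triples consisting of $g$, $L$
and an irreducible module of this twisted group algebra.
\end{thm}

\pf
(i) The object $\Ind W$ is simple. By Lemma \ref{clifford} and
\eqref{frob}, $W$ embeds in an irreducible $g$-twisted module $L$ exactly
when $L$ is a summand of $(\Ind W)_g$, and all these summands are
conjugate. If $W$ is irreducible and admissible, Schur's lemma shows that
$L(0)$ acts on $W(n)$ as $n+c$ for some $c$. The last assertion then
follows from Proposition \ref{graded}.

(ii) The object $\tilde L$ is semisimple of finite length, and so is
$\tilde L^G\simeq L$. For $h\in H$ choose $\phi(h)\in GL(L)$ with
$\phi(h)Y_L(a,z)=Y_L(ha,z)\phi(h)$. By Schur's lemma, $\phi(h)$ is unique
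up to a scalar. By \eqref{frob} with $W=L$ and $\Ind W\simeq\tilde L$, the
$\phi(h)$ form a basis of $\End_{V^G}(L)$. The parametrization follows
from (i) and the double centralizer theorem.
\qed

\begin{rem}
The decomposition of a given twisted module in (ii) was obtained, at
various levels of generality, in \cite{DY,MT,DRY}. What is new here is
that these decompositions produce all irreducible $V^G$-modules. For
example, this applies to all irreducible weak modules of any finite
orbifold of a Heisenberg VOA, or of the vertex algebra of a non-degenerate
even lattice (cf.\ \cite{T2,T3}).
\end{rem}

\begin{thm}\label{rational}
Let $G$ act freely on a VOA $V$; for instance, let $V$ be simple and
$G\subset\mathrm{Aut}(V)$. Then $V^G$ is rational if and only if $V$ is
$g$-rational for all $g\in G$. Likewise, $V^G$ is regular if and only if
$V$ is $g$-regular for all $g\in G$.
\end{thm}

\pf
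Suppose that $V$ is $g$-rational for all $g$, and let $W$ be an admissible
$V^G$-module. By Proposition \ref{graded} and Lemma \ref{clifford},
$\Ind W$ is a semisimple admissible object. So $W$ is completely
reducible. Conversely, suppose that $V^G$ is rational, and let $L$ be an
admissible $g$-twisted module. Then $\tilde L^G$ is completely reducible,
so $\tilde L$ is semisimple. By Lemma \ref{clifford}, its summand $L$ is
completely reducible.

The same argument without gradings shows that all $V^G$-modules are
completely reducible if and only if all $g$-twisted modules are, for every
$g\in G$. By Theorem \ref{irreducible}, all irreducible $V^G$-modules are
ordinary if and only if all irreducible twisted modules are. This proves
the second assertion.
\qed

\subsection{Application to simple current extensions and permutation
orbifolds}

We first return to the situation of \cite{Y}.

\begin{cor}\label{sce}
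Let $D$ be a finite abelian group, and let
$V_D=\oplus_{\alpha\in D}V^\alpha$ be a simple $D$-graded vertex algebra
with all $V^\alpha\neq0$. Then every irreducible weak $V^0$-module is
contained in an irreducible $\chi$-twisted $V_D$-module for a unique
$\chi\in D^*$. If $V_D$ is a VOA with Virasoro vector in $V^0$, then $V^0$
is rational \textup{(}regular\textup{)} if and only if $V_D$ is
$\chi$-rational \textup{(}$\chi$-regular\textup{)} for all $\chi\in D^*$.
\end{cor}

\pf
The abelian group $D^*$ acts faithfully on $V_D$ with fixed points $V^0$.
Apply Theorems \ref{irreducible} and \ref{rational}.
\qed

\medskip
A rational $C_2$-cofinite VOA of CFT-type is regular \cite{ABD}. So
Corollary \ref{sce} contains the theorems of \cite{Y} recalled in the
introduction. Next we give a case of (O1) which needs no cofiniteness.

\begin{cor}
Let $V$ be a simple rational VOA and $G$ a subgroup of the symmetric group
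$S_n$. Then $(V^{\otimes n})^G$ is rational.
\end{cor}

\pf
The VOA $V^{\otimes n}$ is simple \cite{FHL}. Barron, Dong and Mason
\cite{BDM} proved that, for rational $V$, it is $g$-rational for every
permutation $g$. Apply Theorem \ref{rational} to the image of $G$ in
$\mathrm{Aut}(V^{\otimes n})$.
\qed

\begin{rem}
Let $V$ be a simple VOA. By Theorem \ref{rational}, $V^G$ is rational if
and only if $V^{\langle g\rangle}$ is rational for every $g\in G$. Finite
orbifolds of simple VOAs are simple \cite{DM}, so a cyclic orbifold is
reached through successive orbifolds of prime order of simple VOAs. Hence
(O1) is equivalent to its special case for groups of prime order. We have
not been able to settle this case. It would follow if rationality always
implied $g$-rationality. If $V$ is of CFT-type and strongly finitely
generated, then rationality implies regularity by \cite{DGRZ}, and (O1)
follows from \cite{SuY}.
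\end{rem}

\end{document}
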